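\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\renewcommand{\S}{\mathbb{S}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\mc}{\mathcal}
\renewcommand{\div}{\operatorname{div}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\numberwithin{equation}{section}

\title[A monotonicity formula in similarity coordinates]{A monotonicity formula in similarity coordinates and universal blowup for superconformal wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a Lyapunov functional in similarity coordinates for the focusing wave equation in three spatial dimensions with a superconformal power $3<p\leq 4$. We deduce that every finite-energy solution which breaks down in finite time converges to the ODE blowup profile at each of its first singular points. No assumption is made on the symmetry, sign, size, or genericity of the data.
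\end{abstract}

\section{Introduction}

\noindent The simplest way for a nonlinear wave to break down is one in which the Laplacian plays no role. The focusing equation
\begin{equation}
\label{eq:main}
\left\{
\begin{array}{l}
(\partial_t^2-\Delta_x)u(t,x)=|u(t,x)|^{p-1}u(t,x) \\
u[0]=(f,g)
\end{array}
\right.
\end{equation}
for a real-valued $u$ on $[0,T)\times\R^3$, where $u[t]:=(u(t,\cdot),\partial_t u(t,\cdot))$, has the \emph{ODE blowup solution}
\[ u^T(t,x)=c_p(T-t)^{-a},\qquad a:=\tfrac{2}{p-1},\qquad c_p:=[a(a+1)]^{\frac{1}{p-1}}. \]
On the basis of numerical experiments, Bizo\'n, Chmaj, and Tabor \cite{BizChmTab04} conjectured that $u^T$ describes the blowup of generic large data. This motivated a series of stability theorems for $u^T$, among them Donninger's result \cite{Don17} for $p=5$ and radial perturbations in the energy space. Such theorems concern data close to $u^T[0]$. They leave open which singularities are formed by all other solutions.

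For the subcritical heat equation, Giga and Kohn \cite{GigKoh85, GigKoh89} answered the corresponding question with a monotonicity formula in similarity coordinates. An analogous formula for Eq.~\eqref{eq:main} is due to Antonini and Merle \cite{AntMer01} and Merle and Zaag \cite{MerZaa05}, but it holds only up to the conformal power $p=3$. For $3<p<5$, the available functionals carry an exponential factor in the similarity time and do not even give the expected blowup rate.

In this paper we find a scale-invariant monotonicity formula in the range $3<p\leq 4$. Its dissipation controls \emph{all} first derivatives in similarity coordinates, so it determines the rate and the profile at the same time. The result is that, at the maximal time of existence, there is no singularity other than ODE blowup. The set $\Sigma_{f,g}$ of first singular points is defined in Section \ref{sec:sol}.

\begin{theorem}
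\label{thm:main}
Let $3<p\leq 4$ and $(f,g)\in H^1\times L^2(\R^3)$. Suppose that the solution $u$ of Eq.~\eqref{eq:main} has a finite maximal time of existence $T=T_{f,g}$. Then $\Sigma_{f,g}$ is compact and nonempty, and for every $x_0\in\Sigma_{f,g}$ there exists a sign $\iota\in\{-1,1\}$ such that
\begin{align*}
(T-t)^a\,u\big(t,x_0+(T-t)\,\cdot\,\big)&\to \iota c_p &&\mbox{in } H^1(\B^3_L), \\
(T-t)^{a+1}\,(\partial_t u)\big(t,x_0+(T-t)\,\cdot\,\big)&\to \iota a c_p &&\mbox{in } L^2(\B^3_L)
\end{align*}
as $t\to T-$, for every $L>0$. If $(f,g)\in H^2\times H^1(\R^3)$, then in addition
\begin{equation}
\label{eq:rate}
\frac{\|u(t,\cdot)-\iota u^T(t,\cdot)\|_{L^\infty(\B^3_{T-t}(x_0))}}{\|u^T(t,\cdot)\|_{L^\infty(\B^3_{T-t}(x_0))}}\lesssim (T-t)^{\frac{1}{p-1}}.
\end{equation}
\end{theorem}

It also follows that every finite-time blowup is stable. In particular, the threshold between blowup and global existence consists of global solutions.

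\begin{corollary}
\label{cor:cont}
Let $3<p\leq 4$. The map $(f,g)\mapsto T_{f,g}$ is continuous from $H^1\times L^2(\R^3)$ to $(0,\infty]$. Hence the set of data that lead to finite-time blowup is open.
\end{corollary}

\subsection{Energy solutions and singular points}
\label{sec:sol}

From now on $3<p\leq 4$ and $\mc H:=H^1\times L^2(\R^3)$. We use the following standard consequences of the Strichartz estimates, see e.g.~\cite{GinSofVel92, Sog08}.
\begin{enumerate}
\item[(W1)] For $(f,g)\in\mc H$ there is a unique maximal solution $u$ with $u[\cdot]\in C([0,T_{f,g}),\mc H)$ and $u\in L^4_{\mathrm{loc}}([0,T_{f,g}))L^{12}(\R^3)$. If $\|(f,g)\|_{\mc H}\leq M$, it exists on an interval $[0,t_M]$, on which both norms are bounded in terms of $M$. One may take $t_M\to\infty$ as $M\to 0$.
\item[(W2)] If $(f_n,g_n)\to (f,g)$ in $\mc H$ and $t_0<T_{f,g}$, then $T_{f_n,g_n}>t_0$ for large $n$ and $u_n[\cdot]\to u[\cdot]$ in $C([0,t_0],\mc H)$.
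\item[(W3)] Regularity in $H^2\times H^1$ persists on $[0,T_{f,g})$. Data in $C^\infty_c\times C^\infty_c$ lead to $C^2$ solutions with compact support in space.
\item[(W4)] Two solutions whose data agree on $\B^3_r(x_0)$ agree for $|x-x_0|<r-t$, as long as both exist.
\end{enumerate}

\begin{definition}
Let $T_{f,g}<\infty$. A point $x_0\in\R^3$ is \emph{regular} if, for some $r>0$,
\[ \sup_{t\in[0,T_{f,g})}\|u[t]\|_{H^1\times L^2(\B^3_r(x_0))}<\infty. \]
All other points are called \emph{first singular points}. They form the set $\Sigma_{f,g}$.
\end{definition}

\subsection{Related work}

Blowup for data of negative energy goes back to Levine \cite{Lev74}. Caffarelli and Friedman \cite{CafFri86} obtained ODE behavior under sign and monotonicity conditions on the data. For general data and $p\leq 3$, Merle and Zaag \cite{MerZaa03, MerZaa05} proved the ODE rate. They identified the profile in one dimension \cite{MerZaa07}, and for radial solutions away from the origin \cite{MerZaa11}. In higher dimensions they described the blowup surface near points where the profile is assumed to be a Lorentz transform of $u^T$ \cite{MerZaa15}. We refer to Zaag's survey \cite{Zaa26}.

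For $3<p<5$, the closest earlier results are the upper bounds of Killip, Stovall, and Vi\c{s}an \cite{KilStoVis14} and of Hamza and Zaag \cite{HamZaa13, HamZaa25}. They apply at all non-characteristic points but miss the ODE rate by a power of $T-t$. Kaabi \cite{Kaa26} recently obtained the ODE rate under the assumption that the solution stays close to multiples of explicit profiles.

The stability of $u^T$ is studied in \cite{DonSch12, DonSch16, Don17, Ost24}, and that of entire ODE-type blowup surfaces in \cite{KadLi26}. We use \cite{DonSch16} only to obtain the rate of convergence in Eq.~\eqref{eq:rate}. Cazenave, Martel, and Zhao \cite{CazMarZha20} constructed solutions that blow up on any given compact set, so one should not expect more structure of $\Sigma_{f,g}$.

Finally, Bizo\'n, Breitenlohner, Maison, and Wasserman \cite{BizBreMaiWas10} found nonconstant self-similar solutions of the cubic equation which are smooth in the backward lightcone but singular outside of it. This suggests that a classification of first singularities has to use the exterior of the cone, and our functional does so.

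\subsection{Outline of the proof}

The scheme is that of Giga and Kohn, and the functional comes from the classical multiplier method, cf.~\cite{Mor68}. What is new is the multiplier.

\begin{itemize}
\item We pass to similarity coordinates $(\tau,\xi)$, in which $u^T$ becomes the constant $\psi=1$. Since $u$ exists on all of $\R^3$ up to time $T$, the function $\psi$ is defined for all $\xi\in\R^3$ and not just in the cone $|\xi|\leq 1$.

\item We combine the energy, dilation, and virial identities with radial weights. The constants $0$ and $\pm1$ solve the equation, so we ask that all undifferentiated terms cancel. This gives a system of ODEs for two of the weights, $H$ and $G$, which we solve by hypergeometric functions. The virial weight $G$ is unbounded at $|\xi|=1$ and has a tail outside the cone.

\item A third weight $W$ remains free. The derivative of the functional is the integral of a quadratic form in $(\partial_\tau\psi,\nabla\psi)$, and the definiteness of this form is a differential inequality for $W$. We solve it separately inside and outside the cone. The two pieces can be joined if $W$ jumps downwards at $|\xi|=1$. This is the only delicate point, and it is where $p\leq 4$ is essential.

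\item The functional is nonnegative, as one sees by moving the vertex of the cone into the past. The analogous sign property in \cite{GigKoh89, AntMer01} plays the same role there. Hence $\partial_\tau\psi$ and $\nabla\psi$ are square integrable on $(0,\infty)\times\B^3_L$, and the local theory forces $\psi$ to converge to $0$, $1$, or $-1$. The limit $0$ occurs only at regular points.
\end{itemize}

\subsection{Additional remarks}

We do not cover the whole subcritical range, and we do not know whether Theorem \ref{thm:main} holds for $4<p<5$. The jump condition requires a bound on the $L^2$-norm of the singular weight across the cone, and this norm diverges as $p\to 5$. Some restriction on $p$ is necessary. For $p=5$ there are type II singularities \cite{KriSchTat09}, and for odd $p\geq 7$ there are nonconstant self-similar profiles \cite{BizMaiWas07}.

We also make no claim about later points of the blowup surface. The conclusion cannot hold there as stated, since Lorentz transforms of $u^T$ occur.

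\subsection{Notation}

We write $\B^3_r(x_0)$ for the open ball with center $x_0$ and radius $r$, and we omit the center if it is $0$. Integrals without a specified domain are taken over $\R^3$ with respect to $\xi$. We set $y_+:=\max\{y,0\}$ and
\[ \beta:=2a+1,\qquad \delta:=2a-1,\qquad \epsilon:=2-2a. \]
Thus $a\in[\frac23,1)$, $\delta\in[\frac13,1)$, $\delta+\epsilon=1$, and $a(p+1)=\beta+1$. We also use
\[ \rho:=|\xi|,\qquad s:=\rho^2,\qquad z:=s-1. \]
All weights are regarded as functions of $s$, and a prime on a weight means $\d/\d s$. In particular, $\rho\partial_\rho W=2sW'$. Implicit constants may depend on $p$.

\section{The basic identity}

\subsection{Similarity coordinates}

Let $x_0\in\R^3$ and let $T\in(0,T_{f,g}]$ be finite. We call $(T,x_0)$ the \emph{vertex} and set
\[ \tau=-\log(T-t)+\log T,\qquad \xi=\frac{x-x_0}{T-t},\qquad u(t,x)=c_p(T-t)^{-a}\psi(\tau,\xi). \]
With $\mc D:=\partial_\tau+\xi\cdot\nabla$ and $\phi:=\mc D\psi$ we have $\partial_t u=c_p(T-t)^{-a-1}(\phi+a\psi)$. Eq.~\eqref{eq:main} becomes
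\begin{equation}
\label{eq:sys}
\mc D\psi=\phi,\qquad \mc D\phi=\Delta\psi-\beta\phi-V'(\psi),
\end{equation}
where
\[ V(\psi):=a(a+1)\big(\tfrac12\psi^2-\tfrac{1}{p+1}|\psi|^{p+1}\big). \]
The zeros of $V'$ are $0$ and $\pm 1$, and
\begin{equation}
\label{eq:V}
\psi V'(\psi)=(p+1)V(\psi)-(a+1)\psi^2.
\end{equation}
We abbreviate $\mc E:=\frac12\phi^2+\frac12|\nabla\psi|^2+V(\psi)$ and $\omega:=\frac12\psi^2$. For $C^2$ solutions, Eq.~\eqref{eq:sys} gives the local identities
\begin{align}
(\mc D^2+\beta\mc D-\Delta)\omega&=\phi^2-|\nabla\psi|^2-\psi V'(\psi), \label{eq:vir} \\
\mc D\mc E&=\div(\phi\nabla\psi)-\beta\phi^2-|\nabla\psi|^2, \label{eq:en} \\
(\mc D+\beta+1)(\phi\nabla\psi)&=\div(\nabla\psi\otimes\nabla\psi)+\nabla(\phi^2-\mc E). \label{eq:mom}
\end{align}

\subsection{The fixed weights}

Two of our weights are built from the single function
\[ Q(s):=\left\{\begin{array}{ll}
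\frac{2a}{3}\,{}_2F_1(1,\frac32-a;\frac52;s) & \mbox{if } 0\leq s\leq 1 \\[1mm]
\frac{2a}{\delta s}\,{}_2F_1(1,-\frac12;a+\frac12;\frac1s) & \mbox{if } s\geq 1.
\end{array}\right. \]
By Gauss' formula \cite[Eq.~15.4.20]{DLMF}, both expressions equal $1$ at $s=1$. For $s\neq 1$ we set
\[ R:=(sQ)',\qquad H:=\frac{Q-\beta zR}{\delta},\qquad G:=a(R-H). \]
For $s<1$ we have
\begin{equation}
\label{eq:serin}
Q=\sum_{j=0}^\infty q_js^j,\qquad R=\sum_{j=0}^\infty (j+1)q_js^j,\qquad q_0=\frac{2a}{3},\qquad \frac{q_j}{q_{j-1}}=\frac{2j+1-2a}{2j+3},
\end{equation}
and for $s>1$,
\begin{equation}
\label{eq:serout}
sQ=\frac{2a}{\delta}-\sum_{j=1}^\infty \frac{n_j}{s^j},\qquad R=\sum_{j=1}^\infty \frac{jn_j}{s^{j+1}},\qquad n_1=\frac{2a}{\delta\beta},\qquad \frac{n_j}{n_{j-1}}=\frac{2j-3}{2j+\delta}.
\end{equation}
All $q_j$ and $n_j$ are positive. Hence $Q$ and $R$ are bounded below by a positive constant on every bounded interval.

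\begin{lemma}
\label{lem:weights}
We have $R\lesssim |z|^{a-1}$ near $s=1$, and $0<H<R\lesssim s^{-2}$ for large $s$. The inequalities $0<H<R$ hold for all $s>1$. The functions $Q$, $H$, and $zG$ are locally absolutely continuous on $[0,\infty)$, and for $s\neq 1$,
\begin{align}
2zR&=(2a+\delta z)Q-2a, \label{eq:QR} \\
sQ'&=R-Q,\qquad 2(zR)'=Q'+\delta R,\qquad 2szR'=-Q-(\epsilon s+z)R, \label{eq:R'} \\
\rho\partial_\rho H&=Q-R-\beta sR=-3H-(p+1)G, \label{eq:H'} \\
\partial_\rho(zG)&=a\rho(2G-H). \label{eq:G'}
\end{align}
\end{lemma}

\begin{proof}
Eq.~\eqref{eq:QR} follows by comparing coefficients in Eqs.~\eqref{eq:serin} and \eqref{eq:serout}. Differentiating it and using $R=(sQ)'$ gives Eq.~\eqref{eq:R'}. The series for $R$ are
\begin{equation}
\label{eq:Rhyp}
R=\tfrac{2a}{3}\,{}_2F_1(2,\tfrac32-a;\tfrac52;s)\quad (s<1),\qquad R=\tfrac{2a}{\delta\beta s^2}\,{}_2F_1(2,\tfrac12;a+\tfrac32;\tfrac1s)\quad (s>1).
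\end{equation}
Thus $R\lesssim|z|^{a-1}$ near $s=1$ by \cite[Eq.~15.4.23]{DLMF}, and $Q$ is locally absolutely continuous. By Eq.~\eqref{eq:QR}, so are $zR$ and
\[ H=\tfrac{2a}{\delta}-sQ-zR=\tfrac{2a}{\delta}+a-\tfrac12(1+\beta s)Q. \]
For $s>1$, the first of these formulas gives $H=\sum_{j\geq1}j(n_j-n_{j+1})s^{-j-1}$, whence $0<H<R$. The second one gives $2H'=-Q'-\beta R$. Since $Q=\delta H+\beta zR$, we obtain
\[ 2sH'=Q-R-\beta sR=\delta H-(\beta+1)R=-3H-(p+1)G. \]
Finally,
\[ 2(zG)'=a\big[Q'+\delta R-2H+z(Q'+\beta R)\big]=a(2aR-\beta H)=a(2G-H). \qedhere \]
\end{proof}

\subsection{The functional}

We call $W:[0,\infty)\to\R$ \emph{admissible} if it has compact support and is absolutely continuous on $[0,1)$ and on $(1,\infty)$, with integrable derivative. For such a weight we define
\begin{equation}
\label{eq:F}
\mc F(\psi,\phi):=\int\Big[(H+W)\mc E-W\phi\,\xi\cdot\nabla\psi-G\psi\big(\phi+\xi\cdot\nabla\psi+\tfrac{\beta}{2}\psi\big)\Big].
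\end{equation}
Furthermore, we set
\begin{equation}
\label{eq:PN}
P:=\beta R-2sW'-\epsilon W,\qquad N:=\rho^{-1}(Q+2aR+zP-\epsilon W)
\end{equation}
and, with $\psi_\tau=\partial_\tau\psi$ and $\psi_\rho=\partial_\rho\psi$,
\begin{equation}
\label{eq:K}
K:=P\psi_\tau^2+N\psi_\tau\psi_\rho+Q\psi_\rho^2+R\big(|\nabla\psi|^2-\psi_\rho^2\big).
\end{equation}

\begin{proposition}
\label{prop:id}
Let $W$ be admissible and let $\psi$ be a $C^2$ solution of Eq.~\eqref{eq:sys} with compact support in $\xi$, locally uniformly in $\tau$. Then
\[ \frac{\d}{\d\tau}\mc F(\psi,\phi)=-\int K-[W(1-)-W(1+)]\int_{\S^2}\psi_\tau^2. \]
\end{proposition}

\begin{proof}
We begin with the term involving $G$. Since $\psi(\phi+\xi\cdot\nabla\psi+\frac\beta2\psi)=(\partial_\tau+2\rho\partial_\rho+\beta)\omega$, Eq.~\eqref{eq:vir} reads
\[ \partial_\tau\big[\psi(\phi+\xi\cdot\nabla\psi+\tfrac\beta2\psi)\big]=\phi^2-|\nabla\psi|^2-\psi V'(\psi)+\big[\Delta-\rho^2\partial_\rho^2-(\beta+1)\rho\partial_\rho\big]\omega. \]
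Let $\bar\omega(\rho):=\int_{\S^2}\omega(\tau,\rho\theta)\,\d\theta$. We integrate by parts twice, using first Eq.~\eqref{eq:G'} and then Eq.~\eqref{eq:H'}. There are no boundary terms at $\rho=1$, because $zG$ and $H$ are absolutely continuous. This gives
\begin{align*}
\int G\big[\Delta-\rho^2\partial_\rho^2-(\beta+1)\rho\partial_\rho\big]\omega
&=\int_0^\infty\big[\partial_\rho(\rho^2zG)+(2\rho-(\beta+1)\rho^3)G\big]\partial_\rho\bar\omega\,\d\rho \\
&=-a\int_0^\infty\rho^3H\partial_\rho\bar\omega\,\d\rho=-(a+1)\int G\psi^2.
\end{align*}
In view of Eq.~\eqref{eq:V}, we conclude that
\begin{equation}
\label{eq:Gpart}
\frac{\d}{\d\tau}\int G\psi(\phi+\xi\cdot\nabla\psi+\tfrac\beta2\psi)=\int G\big[\phi^2-|\nabla\psi|^2-(p+1)V(\psi)\big].
\end{equation}

Next, Eq.~\eqref{eq:en} yields, for $A\in\{H,W\}$,
\begin{equation}
\label{eq:Apart}
\frac{\d}{\d\tau}\int A\mc E=\int\big[(3A+\rho\partial_\rho A)\mc E-(\partial_\rho A)\phi\psi_\rho-A(\beta\phi^2+|\nabla\psi|^2)\big].
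\end{equation}
Here and in the next two formulas $\partial_\rho W$ is understood as a measure. From Eq.~\eqref{eq:mom} we obtain
\[ \frac{\d}{\d\tau}\int W\rho\phi\psi_\rho=\int\big[(\epsilon W+\rho\partial_\rho W)\rho\phi\psi_\rho-W|\nabla\psi|^2-(\rho\partial_\rho W)\psi_\rho^2-(3W+\rho\partial_\rho W)(\phi^2-\mc E)\big]. \]
Subtracting this from Eq.~\eqref{eq:Apart} with $A=W$, and using $\phi-\rho\psi_\rho=\psi_\tau$, we find
\begin{equation}
\label{eq:Wpart}
\frac{\d}{\d\tau}\int W(\mc E-\rho\phi\psi_\rho)=\int\psi_\tau\big[(\epsilon W+\rho\partial_\rho W)\phi-(\partial_\rho W)\psi_\rho\big].
\end{equation}
The jump of $W$ contributes $-[W(1-)-W(1+)]\int_{\S^2}\psi_\tau^2$ to the right-hand side.

Now we subtract Eq.~\eqref{eq:Gpart} from Eq.~\eqref{eq:Apart} with $A=H$. By Eq.~\eqref{eq:H'}, the terms with $V(\psi)$ cancel. Since $\frac{p-1}{2}G+H=R$ and $\frac{p+3}{2}G+\beta H=\beta R$, the difference is
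\[ -\int\big[\beta R\phi^2+(\partial_\rho H)\phi\psi_\rho+R|\nabla\psi|^2\big]. \]
We add the absolutely continuous part of Eq.~\eqref{eq:Wpart} and insert
\[ \phi=\psi_\tau+\rho\psi_\rho,\qquad \rho\partial_\rho H=Q-R-\beta sR,\qquad \rho\partial_\rho W=\beta R-P-\epsilon W. \]
The result is $-\int K$.
\end{proof}

\section{Construction of the free weight}
\label{sec:W}

\noindent In this section we regard $K$ as a quadratic form in $(\psi_\tau,\nabla\psi)\in\R^4$ and prove the following.

\begin{proposition}
\label{prop:W}
There exists an admissible weight $W$ with $W(1-)>W(1+)$ such that, for every $L>0$ and some $c_L>0$,
\[ K\geq c_L\big(\psi_\tau^2+|\nabla\psi|^2\big)\qquad\mbox{for almost all }\xi\in\B^3_L. \]
\end{proposition}

The angular term in Eq.~\eqref{eq:K} is positive for any $W$, so the task is to arrange $P>0$ and $N^2<4PQ$, with suitable uniformity. We will do this with $\epsilon W(1-)>1>\epsilon W(1+)$. Throughout we use
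\[ \Theta:=\frac RQ,\qquad E:=Q-2azR. \]

\subsection{Inside the lightcone}

For $s<1$, Eqs.~\eqref{eq:serin} and \eqref{eq:QR} give $2(1-s)R=2a-(1+\delta s)Q\leq 2q_0$. Thus
\begin{equation}
\label{eq:inbounds}
(1-s)R\leq q_0\leq Q\leq R.
\end{equation}
Moreover, $R$ is increasing. So is $\Theta=1+sQ'/Q$, because $\log Q$ is a convex function of $\log s$.

\begin{lemma}
\label{lem:inint}
We have
\[ a(1-a)\int_0^1R\Theta\,\d s\leq\frac{62}{81}<\frac{11}{14}\leq\int_0^1s^{1-a}R\,\d s. \]
\end{lemma}

\begin{proof}
Eq.~\eqref{eq:R'} implies
\[ \big[s(1-s)R\Theta\big]'=R-\delta sR\Theta-(1-s)R\Theta(\Theta-1). \]
The bracket vanishes at $s=0$ and is $O((1-s)^\delta)$ as $s\to1-$. Since $\int_0^1R\,\d s=Q(1)=1$, we infer
\[ \delta\int_0^1sR\Theta\,\d s+\int_0^1(1-s)R\Theta(\Theta-1)\,\d s=1. \]
By Eq.~\eqref{eq:inbounds}, $(1-s)R\Theta\leq q_0+(1-s)R\Theta(\Theta-1)$. As $\delta<1$, it follows that $\int_0^1R\Theta\,\d s\leq\frac1\delta+\frac{2a}{3}$. For $a\in[\frac23,1)$ we have $a(1-a)/\delta\leq\frac23$ and $a^2(1-a)\leq\frac4{27}$, which gives the first bound.

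For the last bound we use $\sum_jq_j=1$ and $q_0\leq\frac23$:
\[ \int_0^1s^{1-a}R\,\d s=\sum_{j=0}^\infty\frac{j+1}{j+2-a}\,q_j\geq\tfrac34q_0+\tfrac67(1-q_0)\geq\tfrac{11}{14}. \qedhere \]
\end{proof}

\begin{lemma}
\label{lem:in}
There exists a $W$ on $[0,1)$, with integrable derivative, such that $\epsilon W(1-)>1$ and $K\gtrsim\psi_\tau^2+|\nabla\psi|^2$ for $0<\rho<1$.
\end{lemma}

\begin{proof}
Fix $\lambda\in(1,2)$ with $\frac{62}{81}\lambda<\frac{11}{14}$ and define
\[ Y(s):=as^{a-1}\int_0^s\sigma^{1-a}R(\sigma)\big[1-\lambda a(1-a)\Theta(\sigma)\big]\d\sigma,\qquad \epsilon W:=E+Y. \]
By Lemma \ref{lem:inint}, $Y(1)>0$, and therefore $\epsilon W(1-)=1+Y(1)>1$. Since $\Theta$ is increasing, the integrand changes sign only once, from positive to negative. Hence $Y\geq0$ on $[0,1]$. Since $R$ is increasing, we also have $Y\leq asR$.

Eq.~\eqref{eq:R'} gives $E'=(1-a)Q'-a\delta R$, so that
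\[ 2sE'+\epsilon E=(\epsilon\beta-2as)R,\qquad 2sY'+\epsilon Y=2asR-\epsilon\lambda a^2sR\Theta. \]
Consequently,
\[ P=\lambda a^2sR\Theta,\qquad \rho N=2asR-(1-s)P-Y. \]
Note that $P\lesssim(1-s)^{2a-2}$, so $W'$ is integrable. By Eq.~\eqref{eq:inbounds}, $0\leq(1-s)P\leq 2asR$. It follows that $|\rho N|\leq 2asR$, that is, $N^2\leq 4PQ/\lambda$. Since $\lambda>1$, we obtain $K\gtrsim\rho^2\psi_\tau^2+|\nabla\psi|^2$.

It remains to remove the factor $\rho^2$. Replacing $W$ by $W-\eta$ adds $\epsilon\eta(\psi_\tau^2+\rho\psi_\tau\psi_\rho)$ to $K$. For small $\eta>0$ this makes $K$ uniformly positive and preserves $\epsilon W(1-)>1$.
\end{proof}

\subsection{Far from the lightcone}

By Eq.~\eqref{eq:serout}, $sR$ is decreasing and $sQ$ is increasing on $(1,\infty)$. Hence $\Theta$ decreases there from $\infty$ to $0$, and there is a unique $s_1>1$ with $a^2\Theta(s_1)=1$. Beyond $s_1$ no free weight is needed.

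\begin{lemma}
\label{lem:far}
If $W=0$ on $[s_1,\infty)$, then $P>0$ and $N^2<4PQ$ there.
\end{lemma}

\begin{proof}
We have $P=\beta R$ and $\beta zR=Q-\delta H$. Thus
\[ s(4PQ-N^2)=4\beta sQR-(2Q-\delta H+2aR)^2=4R(Q-a^2R)+\delta H(4aR-\delta H). \]
The first term on the right is nonnegative for $s\geq s_1$. The second is positive since $0<H<R$.
\end{proof}

\subsection{The layer outside the lightcone}

We turn to the interval $I:=(1,s_1)$, on which $a^2R>Q$. Here Eq.~\eqref{eq:QR} gives $2a(Q-1)=z(2R-\delta Q)>zQ$, so $Q>1+\frac z2$. Also, $H>0$ means $\beta zR<Q$. Hence, on $I$,
\begin{equation}
\label{eq:layer}
R>Q>\rho>1,\qquad z<\frac{a^2}{\beta}<\frac13,\qquad E>\frac Q\beta.
\end{equation}
If we disregard the term $\epsilon W$ in $N$, the condition $N<2\sqrt{PQ}$ says that $y=\sqrt P$ lies between the roots of $zy^2-2\rho\sqrt Q\,y+Q+2aR$. These roots are
\[ y_1:=\frac{Q+2aR}{\rho\sqrt Q+\sqrt E},\qquad y_2:=\frac{Q+2aR}{\rho\sqrt Q-\sqrt E}. \]
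By Eq.~\eqref{eq:PN}, the excess of $P$ over $\beta R$ makes $W$ grow towards the cone. So we have to bound $y_1^2-\beta R$ from above.

\begin{lemma}
\label{lem:y1}
On $I$ we have $y_1^2\leq\frac32a^3(R+\frac34)^2$.
\end{lemma}

\begin{proof}
Set $\kappa:=(\frac{2}{3a})^{1/2}\leq1$. We first show that $sE\geq\kappa^4$. By Eq.~\eqref{eq:QR},
\[ E=2a^2-\mu Q,\qquad \mu:=2a^2-1+a\delta z. \]
If $\mu\leq0$, then $a\delta s\leq 1-a$, and $Q>1$ yields $sE\geq s(1-a\delta z)=1+z(1-a\delta s)\geq1$. If $\mu>0$, we use $Q<\beta E$ and
\[ 1+\beta\mu=2a\delta(a+1)+a\delta\beta z\leq2a\delta(a+1)s \]
to obtain $sE\geq\frac{a}{\delta(a+1)}$. This is at least $\kappa^4$ because, with $b:=a-\frac23\geq0$,
\[ 9a^3-4\delta(a+1)=\tfrac49-\tfrac83b+10b^2+9b^3>0. \]
As a consequence,
\[ \rho\sqrt Q+\sqrt E\geq\rho\sqrt Q+\frac{\kappa^2}{\rho}\geq\sqrt Q+\kappa^2\geq\kappa\big(1+\sqrt Q\big). \]

Now write $\sqrt Q=1+h$ with $h>0$ and set $\theta:=\frac32a-1\in[0,\frac12)$. Since $aR\geq Q/a\geq(1+2h)/a$, we have
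\begin{align*}
a\big(1+\sqrt Q\big)(R+\tfrac34)-Q-2aR&=ahR+\tfrac34a(2+h)-(1+h)^2 \\
&\geq\theta-\tfrac{2-a}{2a}\,\theta h+(\tfrac2a-1)h^2\geq\theta-\theta h+h^2\geq0.
\end{align*}
The last two displays give $y_1\leq\frac a\kappa(R+\frac34)$, as claimed.
\end{proof}

\begin{lemma}
\label{lem:R}
On $I$ we have $1+\epsilon R\leq(z_0/z)^{1-a}$, where $z_0:=\frac{33}{5}$.
\end{lemma}

\begin{proof}
By Eqs.~\eqref{eq:R'} and \eqref{eq:layer},
\[ (z^{1-a}\rho R)'=-\frac{Q}{2\rho}z^{-a}\leq-\tfrac12z^{-a}. \]
By Eq.~\eqref{eq:Rhyp} and \cite[Eq.~15.4.23]{DLMF},
\[ \lim_{s\to1+}\epsilon z^{1-a}\rho R=k(a):=\frac{a\,\Gamma(a-\frac12)\Gamma(2-a)}{\sqrt\pi}. \]
Integration gives $1+\epsilon R\leq1+\epsilon\rho R\leq k(a)z^{a-1}$.

Since $(\log\Gamma)''(x)>x^{-2}$ for $x>0$, the function $\log k$ is convex on $[\frac23,1]$. Moreover, $k(1)=1$, and hence $k(a)\leq k(\frac23)^{3(1-a)}$. The values $\Gamma(\frac16)<5.567$ and $\Gamma(\frac43)<0.893$ give $k(\frac23)<1.871$, so $k(\frac23)^3<z_0$.
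\end{proof}

\begin{lemma}
\label{lem:outint}
We have
\[ \mc I:=(1-a)\int_I(y_1^2-\beta R)_+\,\d s<1. \]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:R}, the set $\{s\in I:R(s)>r\}$ has measure at most $z_0(1+\epsilon r)^{-2/\epsilon}$. For any $r_0\geq0$ we therefore have
\begin{align}
\int_I(R-r_0)_+^2\,\d s&\leq2z_0\int_{r_0}^\infty(r-r_0)(1+\epsilon r)^{-2/\epsilon}\,\d r \nonumber \\
&=\frac{z_0}{2a\delta}(1+\epsilon r_0)^{-2\delta/\epsilon}\leq\frac{z_0}{2a\delta(1+2\delta r_0)}. \label{eq:cake}
\end{align}
The last step is Bernoulli's inequality, which applies since $2\delta\geq\epsilon$. Lemma \ref{lem:y1} reads
\[ y_1^2-\beta R\leq\tfrac32a^3\big(R^2-2r_*R+\tfrac9{16}\big),\qquad r_*:=\frac{\beta}{3a^3}-\frac34. \]
The number $r_*$ is a decreasing function of $a$. It equals $\frac{15}{8}$ at $a=\frac23$, exceeds $\frac34$ at $a=\frac56$, and equals $\frac14$ at $a=1$. Recall also that $R>1$ on $I$.

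Let $a\leq\frac56$. Then $R^2-2r_*R+\frac9{16}$ is at most $(R-r_*)^2$, and it is negative if $R\leq r_*$. Thus Eq.~\eqref{eq:cake} and $a^2(1-a)\leq\frac4{27}$ yield
\[ \mc I\leq\frac{3z_0a^2(1-a)}{4\delta(1+2\delta r_*)}\leq\frac{11}{15\delta(1+2\delta r_*)}. \]
The function $1+2\delta r_*=1+\frac{8}{3a}-\frac{2}{3a^3}-\frac32\delta$ is concave in $a\in[\frac23,\frac56]$, and $\frac{11}{15\delta}$ is convex. So it suffices to compare them at the endpoints. At $a=\frac23$ we have $\frac94>\frac{11}{5}$, and at $a=\frac56$ we have $1+2\delta r_*>2>\frac{11}{10}$. Hence $\mc I<1$.

Let $a\geq\frac56$. Then $R^2-2r_*R+\frac9{16}\leq\frac{17}{16}R^2$ and $a^2(1-a)/\delta\leq\frac{25}{144}$. Eq.~\eqref{eq:cake} with $r_0=0$ gives
\[ \mc I\leq\frac{17}{16}\cdot\frac{3z_0}{4}\cdot\frac{25}{144}<1. \qedhere \]
\end{proof}

\subsection{Proof of Proposition \ref{prop:W}}

On $[0,1)$ we take $W$ from Lemma \ref{lem:in}, and on $[s_1,\infty)$ we set $W=0$. Since $y_1^2$ is integrable on $I$, Lemma \ref{lem:outint} provides a $\lambda\in(1,2)$ such that $\Lambda:=(\lambda y_1^2-\beta R)_+$ satisfies $(1-a)\int_I\Lambda\,\d s<1$. For $s\in I$ we define
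\[ W(s):=\tfrac12s^{a-1}\int_s^{s_1}\sigma^{-a}\Lambda(\sigma)\,\d\sigma. \]
Then $W$ is admissible and $\epsilon W(1+)<1<\epsilon W(1-)$. On $I$ we have
\[ 0\leq\epsilon W<1<Q,\qquad P=\beta R+\Lambda=\max\{\beta R,\lambda y_1^2\}. \]

By Eq.~\eqref{eq:layer}, $E/(sQ)>1/(\beta s)>\frac14$, so $y_2>3y_1$. Moreover, $\beta R<Q/z<y_1y_2$. Thus $y:=\sqrt P$ satisfies $\sqrt\lambda\,y_1\leq y\leq y_2/\sqrt3$, and we obtain
\begin{align*}
0\leq\frac{N}{2\sqrt{PQ}}\leq\frac{Q+2aR+zy^2}{2\rho\sqrt Q\,y}&=1-\frac{(y-y_1)(y_2-y)}{(y_1+y_2)y} \\
&\leq1-\tfrac12\big(1-\lambda^{-\frac12}\big)\big(1-3^{-\frac12}\big).
\end{align*}
Since $P$, $Q$, and $R$ are at least $1$ on $I$, the form $K$ is uniformly positive there. For $s<1$ the same holds by Lemma \ref{lem:in}, and on compact subsets of $[s_1,\infty)$ it follows from Lemma \ref{lem:far} and continuity. \qed

\section{The monotonicity formula}

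\noindent From now on, $\mc F$ is the functional \eqref{eq:F} with the weight $W$ from Proposition \ref{prop:W}.

\begin{lemma}
\label{lem:Fcont}
The functional $\mc F$ is continuous on $\mc H$ and bounded on bounded sets.
\end{lemma}

\begin{proof}
The weights $H$, $W$, and $\rho W$ are bounded, and so is $(1+\rho)G$ outside the shell $\frac12<\rho<2$. In the shell, $|G|\lesssim|\rho-1|^{a-1}$ is square integrable with respect to $\d\rho$. The trace theorem gives
\[ \int_{\frac12<|\xi|<2}G^2\psi^2\lesssim\sup_{\frac12<\rho<2}\|\psi(\rho\,\cdot)\|_{L^2(\S^2)}^2\lesssim\|\psi\|_{H^1(\R^3)}^2. \]
Thus the quadratic part of $\mc F$ is a bounded form on $\mc H$. The remaining term is handled by the embedding $H^1(\R^3)\hookrightarrow L^{p+1}(\R^3)$.
\end{proof}

\begin{theorem}[Monotonicity formula]
\label{thm:mono}
Let $(f,g)\in\mc H$, $x_0\in\R^3$, and let $T\in(0,T_{f,g}]$ be finite. Write $\mc F(\tau):=\mc F(\psi(\tau),\phi(\tau))$ for the solution in similarity coordinates with vertex $(T,x_0)$. Then $\mc F(\tau)\geq0$ for all $\tau\geq0$. For every $L>0$ there is a $c_L>0$, depending only on $p$ and $L$, such that
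\begin{equation}
\label{eq:mono}
\mc F(\tau_2)+c_L\int_{\tau_1}^{\tau_2}\int_{\B^3_L}\big(\phi^2+|\nabla\psi|^2\big)\,\d\xi\,\d\tau\leq\mc F(\tau_1)
\end{equation}
whenever $0\leq\tau_1\leq\tau_2<\infty$.
\end{theorem}

\begin{proof}
First let $f,g\in C^\infty_c(\R^3)$ and $T<T_{f,g}$. Since $\phi=\psi_\tau+\rho\psi_\rho$, Eq.~\eqref{eq:mono} follows from (W3) and Propositions \ref{prop:id} and \ref{prop:W}. Furthermore, $u$ and its first derivatives are bounded on $[0,T]\times\R^3$. Hence $|\psi|+|\phi|+|\nabla\psi|\lesssim e^{-a\tau}$, and these functions are supported in $|\xi|\lesssim e^\tau$. The weights $H$ and $\rho G$ are locally integrable and $O(\rho^{-3})$ at infinity, so
\[ |\mc F(\tau)|\lesssim(1+\tau)e^{-2a\tau}. \]
Being nonincreasing with limit $0$, the function $\mc F(\tau)$ is nonnegative.

For general $(f,g)\in\mc H$ and $T<T_{f,g}$, both assertions follow by approximation, using (W2) and Lemma \ref{lem:Fcont}. Finally, for $\tau$ in a compact interval, $(\psi,\phi)(\tau)\in\mc H$ depends continuously on $T\in(0,T_{f,g}]$, uniformly in $\tau$. So we may let $T\to T_{f,g}-$ if $T_{f,g}<\infty$.
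\end{proof}

Theorem \ref{thm:mono} controls the derivatives of $\psi$. To control its size, we fix a nonnegative $\chi\in C^\infty_c(\B^3_1)$ with $\int\chi=1$ and set
\[ m(\tau):=\int\chi\,\psi(\tau,\cdot). \]

\begin{lemma}
\label{lem:mean}
Let $M\geq1$. In the setting of Theorem \ref{thm:mono}, assume that $\|(f,g)\|_{\mc H}\leq M$ and $T\in[\frac1M,M]$. Then $|m(\tau)|\leq C_M$ for all $\tau\geq0$, where $C_M$ depends only on $p$ and $M$.
\end{lemma}

\begin{proof}
Implicit constants in this proof depend only on $p$ and $M$. By Lemma \ref{lem:Fcont}, $\mc F(0)\lesssim1$, and Theorem \ref{thm:mono} gives
\[ \int_0^\infty\int_{\B^3_1}\big(\phi^2+|\nabla\psi|^2\big)\,\d\xi\,\d\tau\lesssim1. \]
Since $\frac{\d m}{\d\tau}=\int\chi(\phi-\xi\cdot\nabla\psi)$, the oscillation of $m$ on any interval of length $2$ is at most some $C\lesssim1$. As $|m(0)|\lesssim1$, it suffices to bound $m(\tau_0)$ for $\tau_0\geq1$.

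By approximation, Eq.~\eqref{eq:vir} holds for energy solutions in the sense of distributions. We test it with $\vartheta(\tau-\tau_0)\chi(\xi)$, where $\vartheta\in C^\infty_c(-1,1)$ is nonnegative with integral $1$, and move all derivatives onto the test function. Together with Poincar\'e's inequality, this gives
\[ \int_\R\vartheta(\tau-\tau_0)\int\chi|\psi|^{p+1}\,\d\tau\lesssim\int_{\tau_0-1}^{\tau_0+1}\int_{\B^3_1}\big(\psi^2+|\nabla\psi|^2\big)\,\d\xi\,\d\tau\lesssim1+m(\tau_0)^2. \]
By Jensen's inequality, the left-hand side is at least $(|m(\tau_0)|-C)_+^{p+1}$. Since $p+1>2$, the claim follows.
\end{proof}

\section{The blowup profile}

\noindent Now let $T=T_{f,g}<\infty$ and fix $x_0\in\R^3$. For $\tau_0\geq0$, the function
\[ v_{\tau_0}(t,x):=c_p(1-t)^{-a}\psi\big(\tau_0-\log(1-t),\tfrac{x}{1-t}\big) \]
is a translated and rescaled copy of $u$. It solves Eq.~\eqref{eq:main} on $[0,1)\times\R^3$ with data $c_p(\psi,\phi+a\psi)(\tau_0)$. If $L\geq1$, the cone $|x|<L-t$ contains the region $|x|<L(1-t)$. Hence, by (W4), the restriction of $(\psi,\phi)(\tau_0)$ to $\B^3_L$ determines $(\psi,\phi)(\tau)$ on $\B^3_L$ for $\tau\geq\tau_0$.

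\subsection{Convergence in the energy norm}

\begin{proposition}
\label{prop:conv}
There exists an $\iota\in\{-1,0,1\}$ such that $(\psi,\phi)(\tau)\to(\iota,0)$ in $H^1\times L^2(\B^3_L)$ as $\tau\to\infty$, for every $L>0$. If $\iota=0$, then $x_0$ is regular.
\end{proposition}

\begin{proof}
Fix $L\geq1$ and a cut-off $\zeta\in C^\infty_c(\R^3)$ with $\zeta=1$ on $\B^3_L$. By Lemma \ref{lem:mean} and (W1), there is a $\sigma>0$ with the following property. All data within distance $1$ in $\mc H$ of $c_p(b\zeta,ab\zeta)$, for some $|b|\leq\sup|m|$, lead to solutions on $[0,1-e^{-\sigma}]$.

Let $\tau_n\to\infty$ be arbitrary. By Theorem \ref{thm:mono},
\begin{equation}
\label{eq:tail}
\int_{\tau_n-\sigma}^{\tau_n+\sigma}\int_{\B^3_L}\big(\phi^2+|\nabla\psi|^2\big)\,\d\xi\,\d\tau\to0.
\end{equation}
So we can pick $\tilde\tau_n\in[\tau_n-\sigma,\tau_n]$ at which the inner integral tends to $0$. Along a subsequence, $m(\tilde\tau_n)\to b$. Poincar\'e's inequality then shows that $(\psi,\phi)(\tilde\tau_n)\to(b,0)$ in $H^1\times L^2(\B^3_L)$.

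We extend $v_{\tilde\tau_n}[0]$ from $\B^3_L$ to $\R^3$ in such a way that the extensions converge to $c_p(b\zeta,ab\zeta)$ in $\mc H$. The solution with these limiting data is independent of $x$ in the cone $|x|<L-t$. By (W2) and (W4), we obtain
\[ (\psi,\phi)(\tilde\tau_n+\cdot\,)\to(\psi_*,\partial_\tau\psi_*)\qquad\mbox{in }C\big([0,\sigma],H^1\times L^2(\B^3_L)\big), \]
where $\psi_*=\psi_*(\tau)$ solves
\[ \partial_\tau^2\psi_*+\beta\partial_\tau\psi_*+V'(\psi_*)=0,\qquad \psi_*(0)=b,\qquad \partial_\tau\psi_*(0)=0. \]
By Eq.~\eqref{eq:tail}, $\psi_*$ is constant. Hence $b\in\{-1,0,1\}$ and $(\psi,\phi)(\tau_n)\to(b,0)$ along the subsequence.

This shows that the distance of $(\psi,\phi)(\tau)$ to the set $\{(0,0),(\pm1,0)\}$ tends to $0$. By continuity in $\tau$, the trajectory converges to one of the three points. The limit is clearly independent of $L$.

Suppose $\iota=0$. For large $\tau_0$, the restriction of $v_{\tau_0}[0]$ to $\B^3_3$ has an extension so small that the corresponding solution exists on $[0,2]$. By (W4), $v_{\tau_0}[t]$ stays bounded in $H^1\times L^2(\B^3_2)$ for $t<1$. Thus $x_0$ is regular.
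\end{proof}

\subsection{Smoother data}

\begin{lemma}
\label{lem:H2}
If $(f,g)\in H^2\times H^1(\R^3)$, then the convergence in Proposition \ref{prop:conv} holds in $H^2\times H^1(\B^3_L)$, for every $L>0$.
\end{lemma}

\begin{proof}
Let $L\geq1$ and $v:=v_{\tau_0}$. By (W3), the quantities
\[ X(\tau):=\big\|\big(\nabla^2\psi,\nabla(\phi+a\psi)\big)(\tau)\big\|_{L^2(\B^3_L)},\qquad Z(t):=c_p^{-1}\|\nabla_{t,x}\nabla_xv(t)\|_{L^2(\B^3_{L-t})} \]
are finite, and $Z(0)=X(\tau_0)$. Below, $o(1)$ refers to $\tau_0\to\infty$.

By Proposition \ref{prop:conv}, (W1), and (W4), there is a $\sigma>0$ such that the $L^4L^{12}$-norm of $v$ on $\{0\leq t\leq1-e^{-\sigma},\,|x|<L-t\}$ is bounded uniformly in $\tau_0$. Moreover, $\|\nabla v(t)\|_{L^2(\B^3_{L-t})}=o(1)$, uniformly for these $t$. Since $4(p-1)\leq12$, the energy inequality for $\nabla v$ on this truncated cone gives
\[ Z(t)\leq Z(0)+C\int_0^t\|v(t')\|_{L^{12}(\B^3_{L-t'})}^{p-1}\|\nabla v(t')\|_{L^4(\B^3_{L-t'})}\,\d t'. \]
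By interpolation between $L^2$ and $H^1$, the last factor is $o(1)(1+Z(t'))$. Consequently, $Z(t)\leq(1+o(1))Z(0)+o(1)$. Returning to similarity coordinates, we find
\[ X(\tau_0+\sigma')\leq e^{-(a+\frac12)\sigma'}\big[(1+o(1))X(\tau_0)+o(1)\big] \]
uniformly for $\sigma'\in[0,\sigma]$. Iterating with $\sigma'=\sigma$ yields $X(\tau)\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The set of regular points is open. Outside a large ball the data are small, so (W1) and (W4) show that $u[t]$ stays bounded in $H^1\times L^2(\{|x|>r\})$ for $t<T$ if $r$ is large. Hence $\Sigma_{f,g}$ is compact. If it were empty, a finite covering would give $\sup_{t<T}\|u[t]\|_{\mc H}<\infty$, contradicting (W1). For $x_0\in\Sigma_{f,g}$, Proposition \ref{prop:conv} yields $\iota=\pm1$ and the two asserted limits.

It remains to prove Eq.~\eqref{eq:rate}. We use the stability theorem of Donninger and Sch\"orkhuber \cite{DonSch16} in the following form. For $p>3$ there are $L>1$ and $\eta>0$ such that, if $v[0]\in H^2\times H^1(\R^3)$ and
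\[ \|v[0]-u^1[0]\|_{H^2\times H^1(\B^3_L)}\leq\eta, \]
then the solution $v$ exists in the backward lightcone of some point $(T',0)$. In similarity coordinates with this vertex, it converges in $H^2\times H^1(\B^3_1)$ to a Lorentz transform of $u^{T'}$, with error $O((T'-t)^{1/(p-1)})$.

By Lemma \ref{lem:H2}, this applies to $v=\iota v_{\tau_0}$ for large $\tau_0$. The function $v(t,0)$ is locally bounded on $[0,1)$ and tends to infinity as $t\to1-$, so $T'=1$. The Lorentz transform is trivial because the limit in Proposition \ref{prop:conv} is constant. Now Eq.~\eqref{eq:rate} follows from $H^2(\B^3_1)\hookrightarrow L^\infty(\B^3_1)$. \qed

\subsection{Proof of Corollary \ref{cor:cont}}

Lower semicontinuity is part of (W2). Suppose that $(f_n,g_n)\to(f,g)$ in $\mc H$ and $T_{f_n,g_n}\geq T_1>T:=T_{f,g}$ for all $n$ and some finite $T_1$. Pick $x_0\in\Sigma_{f,g}$. We apply Lemma \ref{lem:mean} to the solutions $u_n$ with vertex $(T',x_0)$, where $T<T'<T_1$, and let $n\to\infty$. This gives
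\[ (T'-t)^a\left|\int\chi(\xi)\,u\big(t,x_0+(T'-t)\xi\big)\,\d\xi\right|\leq C \]
for all $t<T$, with $C$ independent of $t$ and $T'$. Now fix $L>1$, choose $T'=t+L(T-t)$, and let $t\to T-$. By Theorem \ref{thm:main}, the left-hand side tends to $c_pL^a$. For large $L$ this is a contradiction. \qed

\end{document}
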